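\documentclass[pra,aps,onecolumn,notitlepage,nofootinbib]{revtex4-1}
\usepackage{times}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcounter{algm}
\newcommand{\boxalgm}[3]{\begin{center}\refstepcounter{algm}\label{#1}%
\framebox{\begin{minipage}{.88\textwidth}{\bf Algorithm \thealgm:} #2 #3\end{minipage}}\end{center}}

\begin{document}

\title{Exact ground states of the Sherrington-Kirkpatrick model in subexponential time}
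\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Finding an exact ground state of the Sherrington-Kirkpatrick spin glass is a standard benchmark for classical and quantum optimisation, and the runtime bounds proven for it have been exponential in the number of spins $n$. Here we give a classical algorithm that solves most instances in time $2^{O(n^{9/10})}$ and polynomial space. It comes from a general reduction: in a mean-field spin glass, any sufficiently accurate approximation algorithm, run repeatedly on slightly corrupted copies of the input, finds the exact optimum after subexponentially many attempts. We also obtain subexponential-time algorithms for finding a maximum cut in almost every graph, and for sampling the Sherrington-Kirkpatrick Gibbs distribution throughout the low-temperature phase.
\end{abstract}

\maketitle

Many hard optimisation problems amount to finding the ground state of a spin glass. The best-studied random family of such problems is the Sherrington-Kirkpatrick (S-K) model~\cite{sk}, in which each pair of $n$ spins interacts through an independent Gaussian coupling. It has long been used to test exact classical solvers~\cite{hartwig}, and more recently to test quantum algorithms. Montanaro~\cite{montanaro} proved that classical branch-and-bound solves most instances in time $O(2^{0.451n})$, and that quantum branch-and-bound solves them in time $O(2^{0.226n})$. Quantum walks~\cite{callison}, more general quantum tree search~\cite{cmyp} and short-path algorithms~\cite{dalzell} have also been applied to the model, and some short-path speedups have since been matched classically~\cite{legall}. These works seek to reduce the constant $c$ in a runtime $2^{cn}$. They leave open whether the problem needs exponential time at all.

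Here we show that it does not. We describe a classical algorithm that finds the exact ground state of most instances in time $2^{O(n^{9/10})}$. As far as we know, no bound of the form $2^{o(n)}$ had been proven before, for either classical or quantum algorithms. The method also handles $\pm1$ couplings, and hence the maximum cut problem on a uniformly random graph. The bounds known to us for that problem were exponential too~\cite{williams,kutzkov}.

Approximate optimisation is much better understood. Montanari~\cite{montanari} (see also~\cite{ams}) gave a polynomial-time algorithm reaching any fixed fraction below one of the optimal energy, assuming a property known as full replica symmetry breaking. Lopatto~\cite{lopatto} has now proven this property, and Chen~\cite{chen} has extended it to zero temperature. Herman et al.~\cite{herman} have reduced the relative error to $\widetilde O(n^{-1/2})$, given oracle access to the Parisi solution. However, nearly optimal configurations can be almost orthogonal to the ground state, and a small random change to the couplings moves the ground state to an almost orthogonal position~\cite{chl}. So local improvement of an approximate solution cannot be expected to give the exact one. Our algorithm instead changes the couplings at random, solves the changed instance approximately, and repeats.

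{\bf Model for spin glass optimisation.} For $x\in\{\pm1\}^n$ and $e\subseteq[n]$, write $\chi_e(x)=\prod_{i\in e}x_i$. The $p$-spin model is
\[ H(x)=n^{-(p-1)/2}\sum_{|e|=p}a_e\chi_e(x), \]
where the couplings $a_e$ are independent samples from a symmetric distribution with variance 1. The S-K model is the case $p=2$. By symmetry we may maximise rather than minimise, so a ground state is a configuration attaining $H_{\max}=\max_xH(x)$. The partition function is $Z_\beta=\sum_xe^{\beta H(x)}$, and the Gibbs distribution is $G_\beta(x)=e^{\beta H(x)}/Z_\beta$. Unless stated otherwise, probabilities are over both the instance and the algorithm's own randomness. We charge unit cost for elementary operations on real numbers and for drawing uniform or Gaussian variables.

{\bf Statement of results.} Our main result is the following.

\begin{thm}\label{thm:main}
Fix $\epsilon>0$. There is a classical randomised algorithm which uses $\poly(n)$ space and returns an exact ground state of the S-K model with probability at least $1-\epsilon$. Its runtime is $2^{O(n^{9/10})}$ for Gaussian couplings, and $2^{O(n^{59/60})}$ for $\pm1$ couplings.
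\end{thm}

The constant in the exponent is $O(1/\epsilon)$, so an extra factor of $\log n$ there makes the success probability tend to 1.

\begin{cor}\label{cor:cut}
Fix $\epsilon>0$. A maximum cut, a maximum bisection and a minimum bisection of a uniformly random graph on $n$ vertices can be found in time $2^{O(n^{59/60})}$ and space $\poly(n)$, with probability at least $1-\epsilon$.
\end{cor}

Behind these results is a reduction from exact to approximate optimisation, Algorithm~\ref{alg:main} below. It treats the approximation algorithm as a black box and needs no information about replica symmetry breaking.

\begin{thm}\label{thm:reduction}
Fix $p\ge2$, a coupling distribution with finite fourth moment, and $\epsilon>0$. There exist $\eta,\tau>0$ such that the following holds for all sufficiently large $n$. Let $\cA$ be any classical or quantum algorithm whose output $Y$ satisfies $\E[H_{\max}-H(Y)]\le\eta n$. Then, with probability at least $1-\epsilon$, Algorithm~\ref{alg:main} with $\lceil2^{\epsilon n}\rceil$ calls to $\cA$ generates every $x$ such that $H(x)\ge H_{\max}-\eta n$.
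\end{thm}

Thus, for every $p$, exact optimisation and arbitrarily accurate approximation have the same exponential growth rate of complexity. Finally, the method extends to positive temperature.

\begin{thm}\label{thm:sampling}
Fix a rational $\beta>1$ and $\epsilon>0$. There is a classical randomised algorithm with runtime $2^{O(n^{3/4}\log n)}$ which does the following on all but an $\epsilon$ fraction of Gaussian S-K instances. It samples from a distribution within total variation distance $\epsilon$ of $G_\beta$, and with probability at least $1-\epsilon$ it estimates $Z_\beta$ to relative error $\epsilon$.
\end{thm}

Polynomial-time samplers are known for $\beta<1$~\cite{lss,dhmr}. For large $\beta$, Glauber dynamics takes exponential time from its worst starting state~\cite{sellke}. For $\beta>1$ it was recently shown to mix in time $\exp(n^{1-1/40000000})$, provided that its starting state is itself drawn from $G_\beta$~\cite{openai}.

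The proof of Theorem~\ref{thm:reduction} is elementary and self-contained. The other results use known properties of the Parisi solution, including two from the recent preprints~\cite{lopatto,chen}. These are stated in Appendix~\ref{app:lemmas}.

{\bf Perturb-and-repeat algorithm.} The reduction is given as Algorithm~\ref{alg:main}. Step 1(b) is a random gauge transformation, which relabels the configurations so that $\cA$ cannot systematically avoid any of them.

\boxalgm{alg:main}{Perturb and repeat, with subroutine $\cA$ and parameters $\tau\in(0,1/2]$, $N$.}{
\begin{enumerate}
\item Carry out $N$ independent rounds of the following:
\begin{enumerate}
\item Form $a'$ from $a$ by flipping the sign of each coupling independently with probability $2\tau(1-\tau)$.
\item Pick $z\in\{\pm1\}^n$ uniformly, and run $\cA$ on the couplings $(\chi_e(z)a'_e)$ to obtain $y$.
\item Generate the candidate $x=(z_1y_1,\dots,z_ny_n)$.
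\end{enumerate}
\item Return the candidate that is best for the original couplings $a$.
\end{enumerate}}

To see why this works, consider the couplings as viewed from a configuration $x$, meaning the vector $(\chi_e(x)a_e)$. The view from the ground state and the view from the output of $\cA$ are both close, in relative entropy, to the view from a low-temperature Gibbs sample. Relative entropy has no triangle inequality, so this does not make them close to each other; indeed, $\cA$ might never output a ground state. We show that, because $\ln Z_\beta$ is convex in the couplings, a triangle inequality does hold after a little noise has been added. The ground state of a typical instance then has probability $e^{-o(n)}$ of being the output of $\cA$ on a noisy copy. The proof is in Appendix~\ref{app:analysis}.

Perturbing the input is an old heuristic~\cite{charon}. The closest rigorous antecedent is the mixing-time analysis in~\cite{openai}. For Gaussian couplings at fixed temperature, that work observes that the disorder is strongly log-concave given a Gibbs sample, and reverses a relative entropy bound by a transport inequality followed by Gaussian smoothing. Our Lemma~\ref{lem:triangle} is a counterpart of this mechanism for random signs, where Gaussian transport is unavailable. Its proof uses a sequential coupling in the style of Marton~\cite{marton}. We apply it to an arbitrary algorithm and an arbitrary target configuration, with two temperatures that may tend to zero with $n$.

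{\bf Sherrington-Kirkpatrick spin glass.} For Gaussian couplings, $\E[H_{\max}]/n$ converges to $P_*=0.763\dots$~\cite{talagrand}. In Appendix~\ref{app:sk} we show that if $\cA$ reaches expected energy $n(P_*-\eta)$, with $\eta\ge n^{-1/2}$, then $2^{O(n\eta^{4/15})}$ rounds suffice. We also give polynomial-time subroutines achieving $\eta=O(n^{-3/8})$ for Gaussian couplings and $\eta=O(n^{-1/16})$ for $\pm1$ couplings. Together these prove Theorem~\ref{thm:main}.

The subroutine follows Montanari's incremental scheme~\cite{montanari}, with orthogonalised matrix-vector products as in~\cite{bolthausen,reeves,openai,herman}. The continuation of the Parisi diffusion that we use, and the resulting balance between energy and entropy, also appear in~\cite{openai}. We add two ingredients. The update rule is found by linear programming, so no oracle for the Parisi solution is needed. And a comparison of likelihoods carries the guarantee over to $\pm1$ couplings with polynomially small error.

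{\bf Conclusions and further work.} We have shown that the S-K ground state problem has subexponential complexity on typical instances. Exponential fits to the runtimes of particular solvers therefore do not describe the asymptotic difficulty of the problem. Our bounds are far from practical: even ignoring constants, $n^{9/10}$ falls below $0.226n$ only when $n$ is in the millions. Also, unlike branch-and-bound, Algorithm~\ref{alg:main} does not certify that its answer is optimal.

The most immediate question is the true exponent. A subroutine with $\eta=\widetilde O(n^{-1/2})$, the accuracy obtained in the oracle model of~\cite{herman}, would lower $9/10$ to $13/15+o(1)$. Quantum minimum finding~\cite{durr} reduces the number of rounds quadratically, but this changes only the constant in the exponent. It would be interesting to know whether a quantum algorithm can achieve a smaller power of $n$ than any classical one. Another question is whether Theorem~\ref{thm:reduction} holds on graphs of bounded degree, where the error term in Lemma~\ref{lem:triangle} is no longer negligible.

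\appendix

\section{Example: maximum cut}
\label{app:cut}

This appendix derives Corollary~\ref{cor:cut}. We use the fact, shown in the proof of Theorem~\ref{thm:main}, that for $\pm1$ couplings the algorithm generates {\em every} $x$ with $H(x)\ge H_{\max}-n^{15/16}$. It is enough to check that the optimal cuts lie in this set with probability $1-o(1)$, since we can then keep the best cut among the candidates.

Set $a_{ij}=-1$ if $\{i,j\}$ is an edge and $a_{ij}=1$ otherwise. The number of edges cut by $x$ satisfies
\[ 4\,\mathrm{cut}(x)=\sum_{i<j}(1-a_{ij})(1-x_ix_j)=C+\sqrt n\,H(x)-\frac12\Big(\sum_ix_i\Big)^2, \]
where $C$ does not depend on $x$. Let $x^*$ be a uniformly random ground state. By gauge symmetry $x^*$ is uniform on $\{\pm1\}^n$, so $|\sum_ix_i^*|\le n^{2/3}$ with probability $1-o(1)$. Comparing a maximum cut $x$ with $x^*$ then gives $H(x)\ge H_{\max}-n^{5/6}$.

Flipping at most $n^{2/3}$ spins turns $x^*$ into a bisection. With probability $1-o(1)$ the coupling matrix has norm $O(\sqrt n)$, and then these flips change $H$ by $O(n^{5/6})$. So a maximum bisection has energy $H_{\max}-O(n^{5/6})$. A minimum bisection is a maximum bisection of the complementary graph. \qed

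\section{Analysis of Algorithm \ref{alg:main}}
\label{app:analysis}

We write $S$ for Shannon entropy and $D$ for relative entropy, both in nats. Let $h(m)$ be the entropy of a random sign with mean $m$, so that $h''(m)=-1/(1-m^2)$.

Until Lemma~\ref{lem:rounds} we condition on the magnitudes of the couplings. The Hamiltonian is then
\[ H_s(x)=\sum_{e=1}^Lw_es_e\chi_e(x), \]
where the weights $w_e\ge0$ are fixed and $s\in\{\pm1\}^L$ is uniform. Define $x\cdot s$ by $(x\cdot s)_e=\chi_e(x)s_e$. Then $H_s(x)=H_{x\cdot s}(\one)$ and $Z_\beta(x\cdot s)=Z_\beta(s)$, where $\one$ is the all-ones configuration. Set
\[ \phi_\beta(s)=\ln Z_\beta(s)-\beta H_s(\one),\qquad Q_\beta(s)=2^{n-L}e^{-\phi_\beta(s)}. \]
The function $\phi_\beta$ is convex on $\R^L$. If $X$ is a Gibbs sample for the instance $s$, then $X\cdot s$ has distribution $Q_\beta$. For any distribution $\mu$ on $\{\pm1\}^L$,
\begin{equation}\label{eq:DQ}
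0\le D(\mu\|Q_\beta)=\E_\mu[\phi_\beta]-S(\mu)+(L-n)\ln2.
\end{equation}
Let $T$ be the symmetric Markov operator that flips each sign independently with probability $\tau\in(0,1/2]$. Step 1(a) of Algorithm~\ref{alg:main} applies $T^2$. The key estimate is the following substitute for a triangle inequality.

\begin{lem}\label{lem:triangle}
For all distributions $\mu,\nu$ on $\{\pm1\}^L$ and all $\beta\ge0$,
\[ D(T\mu\|T\nu)\le\frac1\tau\Big(8D(\mu\|Q_\beta)+8D(\nu\|Q_\beta)+4\beta^4\sum_ew_e^4\Big). \]
\end{lem}

\begin{proof}
Generate $s\sim\mu$ and $t\sim\nu$ together, one coordinate at a time. Let $\mu_e=\E_\mu[s_e\mid s_{<e}]$ and $\nu_e=\E_\nu[t_e\mid t_{<e}]$. Using a fresh uniform $U_e\in[-1,1]$, put $s_e=1$ if and only if $U_e\le\mu_e$, and $t_e=1$ if and only if $U_e\le\nu_e$. Define
\[ c_e=\frac{\mu_e+\nu_e}2,\qquad d_e=\frac{|\mu_e-\nu_e|}2,\qquad \Delta_e=\frac{d_e^2}{1-c_e^2}\le1,\qquad\Delta=\sum_e\E[\Delta_e], \]
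with $\Delta_e=0$ if $d_e=0$. Given the earlier coordinates, $s_e\ne t_e$ with probability $d_e\le\sqrt{\Delta_e}$. Write $\kappa=\beta^4\sum_ew_e^4$.

We first bound $\Delta$. Form $r\in\{\pm1\}^L$ by taking each $r_e$ to be $s_e$ or $t_e$ according to an independent fair coin. Given $(r,s,t)_{<e}$, the sign $r_e$ has mean $c_e$. Since $-h''$ is convex,
\[ h(c_e)-\tfrac12\big(h(\mu_e)+h(\nu_e)\big)=-\tfrac12\int_0^{d_e}(d_e-y)\big(h''(c_e+y)+h''(c_e-y)\big)dy\ge\tfrac12\Delta_e. \]
Conditioning reduces entropy, so the chain rule gives
\[ S(r)\ge\sum_e\E[h(c_e)]\ge\tfrac12\big(S(\mu)+S(\nu)+\Delta\big). \]
Given $s$ and $t$, the vector $r$ has mean $(s+t)/2$, and
\[ \E[Z_\beta(r)\mid s,t]=Z_\beta\big(\tfrac{s+t}2\big)\prod_{e:\,s_e\ne t_e}\cosh(\beta w_e). \]
By Jensen's inequality, convexity of $\phi_\beta$ and Cauchy-Schwarz,
\[ \E[\phi_\beta(r)]-\tfrac12\big(\E_\mu[\phi_\beta]+\E_\nu[\phi_\beta]\big)\le\frac{\beta^2}2\sum_ew_e^2\,\E[d_e]\le\tfrac12\sqrt{\kappa\Delta}. \]
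Applying (\ref{eq:DQ}) to the distribution of $r$ yields $\Delta\le D(\mu\|Q_\beta)+D(\nu\|Q_\beta)+\sqrt{\kappa\Delta}$. Hence
\begin{equation}\label{eq:Delta}
\Delta\le2D(\mu\|Q_\beta)+2D(\nu\|Q_\beta)+\kappa.
\end{equation}

Next let $y$ be obtained by applying the noise $T$ to $s$, and $y'$ by applying it to $t$. By data processing, $D(T\mu\|T\nu)$ is at most the relative entropy of $(t,y)$ with respect to $(t,y')$. Expand this by the chain rule in the order $t_1,y_1,t_2,y_2,\dots$. In both pairs $t_e$ has conditional mean $\nu_e$, so these terms vanish. In the term for $y_e$ we may also condition on $s_{<e}$, which by convexity can only increase it. Then $y_e\ne t_e$ with probability $\tau+(1-2\tau)\theta_e$, where $\theta_e=\Pr[s_e\ne t_e\mid s_{<e},t_{\le e}]$, whereas $y'_e\ne t_e$ with probability $\tau$. Bounding relative entropy by the $\chi^2$ divergence, the term is at most $\E[\theta_e^2]/\tau$.

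If $\nu_e>\mu_e$, a disagreement requires $t_e=1$. This has conditional probability $(1+\nu_e)/2\ge(1-c_e^2)/4$, so
\[ \E[\theta_e^2\mid s_{<e},t_{<e}]=\frac{2d_e^2}{1+\nu_e}\le4\Delta_e. \]
The case $\nu_e<\mu_e$ is symmetric. Thus $D(T\mu\|T\nu)\le4\Delta/\tau$, and (\ref{eq:Delta}) completes the proof.
\end{proof}

Let $\pi_s(x)$ be the probability that one round of Algorithm~\ref{alg:main} generates $x$ on the instance $s$. For use in Appendix~\ref{app:sampling}, we allow $\cA$ to abort. Let $Y$ be the candidate produced on the instance $s$ by steps 1(b) and 1(c) alone, without noise. Let $\alpha>0$ be the probability, over $s$ and these steps, that there is no abort, and let $\nu$ be the distribution of $Y\cdot s$ given that event. The gauge transformation does not change the distribution of the energy achieved by $\cA$.

\begin{lem}\label{lem:hit}
Let $X$ be any configuration jointly distributed with $s$, and let $\mu$ be the distribution of $X\cdot s$. For all $\lambda\ge0$,
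\[ \E\ln\frac1{\pi_s(X)}\le\ln\frac1\alpha+\E[\ln Z_\lambda]-\lambda(1-2\tau)\E[H_s(X)]+D(T\mu\|T\nu). \]
Moreover, $D(\mu\|Q_\beta)\le\E[\ln Z_\beta]-\beta\E[H_s(X)]$ for all $\beta\ge0$.
\end{lem}

\begin{proof}
Let $f(s)=\Pr[Y=\one\mid s]$. Because $z$ is uniform, $\Pr[Y=x\mid s]=f(x\cdot s)$ for every $x$. It follows that $f=\alpha2^{L-n}\nu$ and $\pi_s(x)=(T^2f)(x\cdot s)$. By concavity of the logarithm,
\[ \E\ln\pi_s(X)=\E_\mu[\ln T^2f]\ge\E_{T\mu}[\ln Tf]=\ln\alpha+(L-n)\ln2-S(T\mu)-D(T\mu\|T\nu). \]
By (\ref{eq:DQ}), $(L-n)\ln2-S(T\mu)\ge-\E_{T\mu}[\phi_\lambda]$. Now $T\mu$ is the distribution of $X\cdot s'$, where $s'$ is obtained by applying $T$ to $s$. As $s'$ is uniform and $\E[H_{s'}(X)]=(1-2\tau)\E[H_s(X)]$, the first claim follows.

For the second, compare $(s,X)$ with the pair consisting of $s$ and a Gibbs sample. Their relative entropy is at most $\E\ln(1/G_\beta(X))$, and it cannot increase under the map $(s,x)\mapsto x\cdot s$.
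\end{proof}

We now include the magnitudes in all expectations.

\begin{lem}\label{lem:rounds}
Suppose that $\cA$ never aborts. Let $\eta,\beta,\lambda\ge0$ and $\epsilon>0$, write $E_0=\E[H(Y)]-\eta n$, and set
\begin{equation}\label{eq:R}
R=\E[\ln Z_\lambda]-\lambda(1-2\tau)E_0+\frac{16}\tau\big(\E[\ln Z_\beta]-\beta E_0\big)+\frac{4\beta^4}\tau\sum_e\E[w_e^4].
\end{equation}
If $N\ge ne^{2R/\epsilon}$, then Algorithm~\ref{alg:main} generates every $x$ with $H(x)\ge H_{\max}-\eta n$, except with probability at most $\epsilon/2+(2/e)^n$.
\end{lem}

\begin{proof}
Among these configurations, let $X$ be one that minimises $\pi_s$. Both $\E[H(X)]$ and $\E[H(Y)]$ are at least $E_0$. Combine Lemmas~\ref{lem:triangle} and~\ref{lem:hit}, using the second claim of the latter for both $X$ and $Y$, and average over the magnitudes. This gives $\E\ln(1/\pi_s(X))\le R$. By Markov's inequality, $\pi_s(X)\ge e^{-2R/\epsilon}$ on all but an $\epsilon/2$ fraction of instances. On such an instance, each of the at most $2^n$ required configurations is missed with probability at most $e^{-n}$.
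\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reduction}]
We have $\sum_e\E[w_e^4]=O(n^{2-p})=O(1)$. The usual bound on a maximum of subgaussian variables gives
\begin{equation}\label{eq:max}
\E\Big[\max_x|H(x)|\,\Big|\,w\Big]=O\Big(\big(n\textstyle\sum_ew_e^2\big)^{1/2}\Big),
\end{equation}
so $\E[H_{\max}]=O(n)$. We next show that the Gibbs entropy is small when $\beta$ is a large constant.

Write $J_e=w_es_e$. The Gibbs mean of $\chi_e$ has the form $m_e=\tanh(y_e+\beta J_e)$, where $y_e$ is independent of $J_e$. Averaging over the sign of $J_e$, and using that $\ln\sech^2$ is 2-Lipschitz,
\[ \E[J_em_e]\ge\beta\,\E\big[J_e^2e^{-2\beta|J_e|}\big]\,\E[\sech^2y_e]. \]
The left-hand sides sum to at most $\E[H_{\max}]$, while $\sum_e\E[J_e^2e^{-2\beta|J_e|}]=(1+o(1))n/p!$. By symmetry between the sets $e$, we get $\E[\sech^2y_e]=O(1/\beta)$. Since $J_e\to0$ in probability, $\E[1-m_e^2]=O(1/\beta)$ for large $n$. A configuration is determined by $p-1$ of its spins and $n-p+1$ of the monomials $\chi_e$. Subadditivity of entropy and the bound $h(m)\le\sqrt{1-m^2}$ therefore give, for each fixed $\beta$ and large $n$,
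\[ \E[\ln Z_\beta]\le\beta\E[H_{\max}]+\E[S(G_\beta)]\le\beta\E[H_{\max}]+O(n\beta^{-1/2}), \]
where the implied constant is independent of $\beta$. As $E_0\ge\E[H_{\max}]-2\eta n$,
\[ R/n=O\Big(\lambda^{-1/2}+\lambda(\tau+\eta)+\frac{\beta^{-1/2}+\beta\eta}\tau\Big)+o(1). \]
Choosing $\lambda$, $\tau$, $\beta$ and $\eta$ in that order makes $R\le\epsilon^2n/4$. The theorem follows from Lemma~\ref{lem:rounds}.
\end{proof}

\section{Runtime bound for the Sherrington-Kirkpatrick model}
\label{app:sk}

In this appendix we define the approximation subroutine and prove Theorem~\ref{thm:main}. Let $\cP(\beta)$ be the value of the Parisi formula, recalled in Appendix~\ref{app:lemmas}. Guerra's bound~\cite{guerra} states that for Gaussian couplings and all $n$ and $\beta$,
\begin{equation}\label{eq:guerra}
\E[\ln Z_\beta]\le n\cP(\beta).
\end{equation}

The subroutine moves each spin from 0 to $\pm1$ in $k$ steps. Take $2\le k\le n$ and $1<\beta\le n$, and divide $\R$ into $n^{10}$ intervals, called bins, of equal Gaussian measure. A {\em rule} is a sequence of transition kernels $K_1,\dots,K_k$ on the grid $n^{-10}\Z\cap[-1,1]$, where $K_j(\cdot\mid m,g)$ also depends on the bin containing a real number $g$. It defines a chain by $m_0=0$ and $m_j\sim K_j(\cdot\mid m_{j-1},g_j)$, with $g_1,\dots,g_k$ independent standard Gaussians. Writing $u_j=\sqrt k(m_j-m_{j-1})$, we require that $m_k\in\{\pm1\}$ and
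\begin{equation}\label{eq:rule}
\E[u_j\mid m_{j-1}]=0,\qquad|\E[u_j^2]-1|\le\frac1n,\qquad\E[u_j^2\mid m_{j-1}]\le b_j,\qquad\E[u_j^4]\le b_j,
\end{equation}
where $b_j=7\big(\beta^2+4k/(k-j+1)\big)$. With $c_j=\E[u_jg_j]$ and $\bar m_j=\E[m_j\mid m_{j-1},g_j]$, the energy and entropy of the rule are
\[ \cE=\frac1k\sum_{j=1}^kc_j,\qquad\cS=\sum_{j=1}^k\E[h(\bar m_j)-h(m_j)]. \]
Note that $|c_j|\le\sqrt2$. The entropy is needed only in Appendix~\ref{app:sampling}.

\boxalgm{alg:approx}{Approximate optimisation, given a rule and a symmetric $n\times n$ matrix $W$.}{
\begin{enumerate}
\item Set $m^0\leftarrow0\in\R^n$ and $\Pi_0\leftarrow0$, and draw $g^1\sim N(0,I)$.
\item For $j=1$ to $k$:
\begin{enumerate}
\item Draw $m_i^j\sim K_j(\cdot\mid m_i^{j-1},g_i^j)$ independently for each $i$, and set $u^j\leftarrow\sqrt k(m^j-m^{j-1})$.
\item Let $v^j$ be the unit vector along $(I-\Pi_{j-1})u^j$. If that vector vanishes, choose a unit vector in $\ker\Pi_{j-1}$ by a fixed convention. Set $\Pi_j\leftarrow\Pi_{j-1}+v^j(v^j)^T$.
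\item Compute $Wv^j$, and set $g^{j+1}\leftarrow(I-\Pi_j)Wv^j+\Pi_j\xi^j$ with a fresh $\xi^j\sim N(0,I)$.
\end{enumerate}
\item Return $x=m^k$.
\end{enumerate}}

By a GOE matrix we mean a symmetric matrix with independent $N(0,1)$ entries above the diagonal and $N(0,2)$ entries on it. Given an instance, let $W_0$ be the symmetric matrix with off-diagonal entries $a_{ij}$ and a fresh $N(0,2)$ diagonal, so that
\begin{equation}\label{eq:HW}
\tfrac12x^TW_0x=\sqrt n\,H(x)+\tfrac12\tr W_0.
\end{equation}
We need three technical lemmas, whose proofs are in Appendix~\ref{app:lemmas}.

\begin{lem}\label{lem:rule}
For all $n$ larger than an absolute constant, and all $k$ and $\beta$ as above, there is a rule with
\[ \beta\cE+\cS\ge\cP(\beta)-1/n\qquad\text{and}\qquad\beta\cE\ge\cP(\beta)-7/\beta^2-1/n. \]
For rational $\beta$, a rule satisfying either chosen inequality, with $2/n$ in place of $1/n$, can be computed in polynomial time.
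\end{lem}

\begin{lem}\label{lem:gauss}
For Gaussian couplings and any rule, Algorithm~\ref{alg:approx} with $W=W_0$ satisfies
\[ \big|\E[H(x)]-n\cE\big|=O\big(n/k+k(\beta^2+\log k)\big). \]
The $n$ sequences $(g_i^j,m_i^j)_{j\le k}$ are independent copies of the chain defined by the rule.
\end{lem}

\begin{lem}\label{lem:sign}
Let the couplings be $\pm1$, and let $k=\Theta(n^{1/16})$. Take $W=\sqrt{1-k^{-2}}\,W_0+W_1/k$, where $W_1$ is a fresh GOE matrix. For any rule, Algorithm~\ref{alg:approx} satisfies $\E[H(x)]\ge n\cE-O(n/k)$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We start with the free energy. By (\ref{eq:guerra}), $\beta P_*\le\cP(\beta)$. Conversely, apply Lemmas~\ref{lem:rule} and~\ref{lem:gauss} with $\beta>1$ fixed and $k=\lceil\sqrt n\rceil$, and let $n\to\infty$. As $H(x)\le H_{\max}$, we obtain $\cP(\beta)\le\beta P_*+7/\beta^2$. Consequently, for all $n$ and all $\beta>1$,
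\begin{equation}\label{eq:free}
\E[\ln Z_\beta]\le n\beta P_*+7n/\beta^2+O(\beta^4).
\end{equation}
The last term is included so that this also holds for $\pm1$ couplings. Indeed, the first three moments of the two coupling distributions agree, and the fourth derivative of $\ln Z_\beta$ in one coupling is $O(\beta^4/n^2)$. Replacing the couplings one at a time therefore changes $\E[\ln Z_\beta]$ by $O(\beta^4)$ (compare~\cite{carmona}).

Now suppose that $n^{-1/2}\le\eta=o(1)$ and that $\cA$ has expected energy at least $n(P_*-O(\eta))$. Apply Lemma~\ref{lem:rounds} with
\[ \beta=\eta^{-1/3},\qquad\lambda=\eta^{-2/15},\qquad\tau=\eta^{2/5}. \]
Here $E_0\ge n(P_*-O(\eta))$, $\sum_e\E[w_e^4]=O(1)$, and $\lambda^4\le\beta^4\le n/\beta^2$. So (\ref{eq:R}) and (\ref{eq:free}) give
\[ R=O\Big(n\Big(\lambda^{-2}+\lambda\tau+\frac{\beta^{-2}+\beta\eta}\tau\Big)\Big)=O(n\eta^{4/15}). \]
For large $n$, therefore, $2^{O(n\eta^{4/15}/\epsilon)}$ rounds generate every $x$ with $H(x)\ge H_{\max}-\eta n$, with probability at least $1-\epsilon$. Bounded $n$ can be handled by exhaustive search.

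It remains to supply $\cA$. For an integer $\beta$ and $k=\beta^3$, Lemma~\ref{lem:rule} lets us compute a rule with $\cE\ge P_*-O(1/k)$. For Gaussian couplings take $\beta=\lceil n^{1/8}\rceil$. Lemma~\ref{lem:gauss} then allows $\eta=n^{-3/8}$, for which $n\eta^{4/15}=n^{9/10}$. For $\pm1$ couplings take $\beta=\lceil n^{1/48}\rceil$. Lemma~\ref{lem:sign} then allows $\eta=n^{-1/16}$, for which $n\eta^{4/15}=n^{59/60}$. Each round takes polynomial time, and only the best candidate has to be stored.
\end{proof}

\section{Proofs of technical lemmas}
\label{app:lemmas}

We first state what we use about the Parisi solution. Let $\beta>1$, and let $\zeta$ be the distribution function of the Parisi measure. This is the probability measure on $[0,1]$ that minimises $\Phi(0,0)-\frac{\beta^2}2\int_0^1t\zeta(t)dt$, where
\[ \Phi_t+\frac{\beta^2}2\big(\Phi_{yy}+\zeta(t)\Phi_y^2\big)=0,\qquad\Phi(1,y)=\ln(2\cosh y). \]
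The minimum value is $\cP(\beta)$. For a standard Brownian motion $B$, let
\[ dY_t=\beta^2\zeta(t)M_t\,dt+\beta\,dB_t,\quad Y_0=0,\qquad M_t=\Phi_y(t,Y_t),\quad C_t=\Phi_{yy}(t,Y_t),\quad\Gamma(t)=\E[M_t^2]. \]
\begin{enumerate}
\item[(P1)] The spatial derivatives of $\Phi$ are bounded and jointly continuous, with $|\Phi_y|\le1$ and $0<\Phi_{yy}\le1$. We have $M_0=0$, $dM_t=\beta C_t\,dB_t$ and $d\Phi(t,Y_t)=\frac{\beta^2}2\zeta(t)M_t^2\,dt+\beta M_t\,dB_t$. Also $\Gamma(t)=t$ on the support of the Parisi measure. These facts are from~\cite{ac,jt}; see also~\cite[Section 2]{lopatto}.
\item[(P2)] The support of the Parisi measure is an interval $[0,q]$ with $0<q<1$~\cite[Theorem 1.1]{lopatto}.
\item[(P3)] $Y_q$ has a density of the form $f(y)\cosh y$, where $f$ is even and non-increasing on $[0,\infty)$~\cite[Lemma 2.2]{chen}.
\end{enumerate}

\begin{proof}[Proof of Lemma \ref{lem:rule}]
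The plan is to continue $M$ until it reaches $\pm1$, cut it into $k$ pieces of equal variance, and round it to the grid.

{\em Continuing the diffusion.} On $[q,1]$ we have $\zeta=1$ and $\Phi(t,y)=\ln(2\cosh y)+\beta^2(1-t)/2$. Use these formulae for all $t\ge q$, so that $M_t=\tanh Y_t$ and $C_t=1-M_t^2$ there. After time $q$, the process $Y$ is the Doob transform of Brownian motion by $\cosh$. So $Y_t$ has density $f_t\cosh$, where $f_t$ is $e^{-\beta^2(t-q)/2}$ times the convolution of $f$ with a centred Gaussian density. Thus
\[ 1-\Gamma(t)=\int f_t\sech,\qquad\Gamma'(t)=\beta^2\E[C_t^2]=\beta^2\int f_t\sech^3. \]
Convolutions of even unimodal functions are even and unimodal. In particular $f*\sech^3$ is largest at 0, which implies $\Gamma'(t)\le\Gamma'(q)$, and $\Gamma'(q)=1$ by (P1) and (P2). Also, $f_t$ and $\sech^2$ both decrease in $|y|$, so they are positively correlated under the probability density $\sech(y)/\pi$. Under this density $\sech^2$ has mean $1/2$. Therefore
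\begin{equation}\label{eq:Gamma}
\frac{\beta^2}2\big(1-\Gamma(t)\big)\le\Gamma'(t)\le1\qquad(t\ge q).
\end{equation}
It follows that $1-q\le2/\beta^2$, that $\Gamma$ increases to 1, and that $M_\infty\in\{\pm1\}$.

Similarly, $f$ and $1+|y|$ are negatively correlated under the same density, and $1+|y|$ has mean less than 3. Since $h(\tanh y)=\ln(2\cosh y)-y\tanh y\le(1+|y|)\sech^2y$,
\begin{equation}\label{eq:hq}
\E[h(M_q)]\le\int f(y)(1+|y|)\sech y\,dy\le3(1-q)\le6/\beta^2.
\end{equation}

{\em An identity for $\cP(\beta)$.} Define $\Psi(t)=\E[h(M_t)]+\beta^2\int_0^t\E[C_r]dr$. Using $\Gamma(t)=t$ on $[0,q]$, It\^o's formula gives
\[ \E[\Phi(q,Y_q)]=\Phi(0,0)+\frac{\beta^2}2\int_0^qt\zeta(t)dt,\qquad\E[Y_qM_q]=\beta^2\int_0^q\big(t\zeta(t)+\E[C_t]\big)dt. \]
Substituting $\Phi(q,Y_q)=h(M_q)+Y_qM_q+\beta^2(1-q)/2$, we find that
\begin{equation}\label{eq:tap}
\cP(\beta)=\Psi(q)+\frac{\beta^2}4(1-q)^2.
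\end{equation}
For $t>q$, It\^o's formula applied to $h(M_t)$ gives $\Psi'(t)=\frac{\beta^2}2(1-\Gamma(t))$.

{\em Cutting into $k$ steps.} Define $t_j$ by $\Gamma(t_j)=j/k$, with $t_k=\infty$, and let $t'_j=t_{j-1}+1/k$. As $\Gamma'\le1$, we have $t'_j\le t_j$. Ignoring the grid and bins for now, take
\[ m_j=M_{t_j},\qquad g_j=\sqrt k\,(B_{t'_j}-B_{t_{j-1}}). \]
Then $\E[u_j^2]=1$ and $\beta\cE=\beta^2\sum_j\int_{t_{j-1}}^{t'_j}\E[C_t]dt$. These intervals cover $[0,q]$, so (\ref{eq:hq}) and (\ref{eq:tap}) give $\beta\cE\ge\cP(\beta)-7/\beta^2$.

By telescoping, $\cS=\ln2+\sum_j\E[h(\bar m_j)-h(m_{j-1})]$. Since $\bar m_j$ is a conditional expectation of $M_{t'_j}$, concavity gives $\E[h(\bar m_j)]\ge\E[h(M_{t'_j})]$. Consider the change of variable $t=t_{j-1}+r$, $y=(j-1)/k+r$, for $0\le r<1/k$. If $y\le q$ then $t=y$, and otherwise $t>q$ and $\Gamma(t)\le y$. As $\Psi(0)=\ln2$,
\[ \beta\cE+\cS\ge\ln2+\sum_j\big(\Psi(t'_j)-\Psi(t_{j-1})\big)\ge\Psi(q)+\frac{\beta^2}2\int_q^1(1-y)dy=\cP(\beta). \]

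For $j<k$, (\ref{eq:Gamma}) implies $k\beta^2(t_j-t_{j-1})\le\beta^2+2k/(k-j)\le b_j/7$. As $C_t\le1$, the variance of $u_j$ given the past is at most $b_j/7$, and
\[ \E[u_j^4]=6k^2\beta^2\int_{t_{j-1}}^{t_j}\E\big[(M_t-M_{t_{j-1}})^2C_t^2\big]dt\le6b_j/7. \]
For $j=k$ both bounds follow from $u_k^2\le4k$.

{\em Rounding.} Let $\gamma=n^{-10}$. Multiply each increment $m_j-m_{j-1}$ by $1-k\gamma$, and round it randomly and without bias to an adjacent multiple of $\gamma$. The partial sums form a martingale in $[-1,1]$ which stays within $2k\gamma$ of $m_j$. Replace its final value by a random sign with that mean, and call the result $(\hat m_j)$. These changes alter $u_j$ by $O(n^{-4})$, pointwise for $j<k$ and in $L^2$ for $j=k$. So (\ref{eq:rule}) holds for large $n$.

Let $K_j$ be the conditional distribution of $\hat m_j$ given $\hat m_{j-1}$ and the bin of $g_j$. Since $g_j$ is independent of $\hat m_{j-1}$, induction shows that the chain with these kernels reproduces the distribution of each triple $(\hat m_{j-1},\text{bin of }g_j,\hat m_j)$. The bin determines $g_j$ to within $O(n^{-4})$ in $L^2$, so $\cE$ changes by $O(n^{-4})$. The new $\bar m_j$ is within $2k\gamma$ of a conditional expectation of $M_{t'_j}$. As $h$ is $\frac12$-H\"older, our lower bound on $\cS$ changes by $O(k\sqrt{k\gamma})=O(n^{-3})$. This proves that the rule exists.

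{\em Computation.} Take as variables the $\poly(n)$ probabilities of the triples $(m_{j-1},\text{bin of }g_j,m_j)$. The conditions (\ref{eq:rule}) are linear in these variables. So are the conditions that consecutive marginals agree, that $m_0=0$ and $m_k\in\{\pm1\}$, and that the bin is uniform and independent of $m_{j-1}$. The objective $\cE$ is linear. To handle $\cS$, approximate $h$ uniformly by a minimum of $\poly(n)$ affine functions, which makes $\E[h(\bar m_j)]$ a sum of minima of linear functions. Either objective can thus be maximised to within $1/n$ by a linear program of polynomial size.
\end{proof}

The other two proofs use a formula for the energy of the output of Algorithm~\ref{alg:approx}, valid for any symmetric $W$. Put
\[ y^j=x-m^j,\qquad r_j=\|(I-\Pi_{j-1})u^j\|/\sqrt n. \]
Since $m^j$ lies in the range of $\Pi_j$, we have $x\cdot v^j=\sqrt{n/k}\,r_j+y^j\cdot v^j$ and $(I-\Pi_j)x=(I-\Pi_j)y^j$. Expanding $x$ in the basis $v^1,\dots,v^k$ gives
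\begin{equation}\label{eq:energy}
\tfrac12x^TWx=\sum_{j<k}\Big(\sqrt{n/k}\,r_j+y^j\cdot v^j\Big)\,(y^j)^T(I-\Pi_j)g^{j+1}+\tfrac12\sum_{j\le k}(x\cdot v^j)^2\,(v^j)^TWv^j.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:gauss}]
Let $\cF_j$ be generated by $g^1,m^1,\dots,g^j,m^j$. We claim that, given $\cF_j$, the compression of $W$ to $\ker\Pi_{j-1}$ is a GOE matrix on that space. This is clear for $j=1$. If it holds for $j$, then orthogonal invariance shows that
\[ (v^j)^TWv^j,\qquad(I-\Pi_j)Wv^j,\qquad(I-\Pi_j)W(I-\Pi_j) \]
are conditionally independent. They are, respectively, $N(0,2)$, a standard Gaussian vector in $\ker\Pi_j$, and a GOE matrix on $\ker\Pi_j$. Only the second enters $g^{j+1}$ and $m^{j+1}$, so the claim holds for $j+1$.

It follows that $g^{j+1}$ is a standard Gaussian vector independent of $\cF_j$, which proves the last assertion of the lemma. The first of the three pieces is never used in the rest of the run, so the second sum in (\ref{eq:energy}) has mean zero.

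Fix $j<k$. Given $\cF_j$, the pairs $(y_i^j,g_i^{j+1})$ are centred and independent over $i$. By the martingale property, $\E[y_i^jg_i^{j+1}\mid\cF_j]=\kappa_i/\sqrt k$, where $\kappa_i=\E[u_i^{j+1}g_i^{j+1}\mid m_i^j]$. So the $j$'th term of the first sum in (\ref{eq:energy}) has conditional expectation
\[ \frac{n^{3/2}}k\,r_j\bar\kappa+\sum_iv_i^j\big(1-(\Pi_j)_{ii}\big)\E\big[(y_i^j)^2g_i^{j+1}\mid\cF_j\big],\qquad\bar\kappa=\frac1n\sum_i\big(1-(\Pi_j)_{ii}\big)\kappa_i. \]
As $|y_i^j|\le2$, the second part is at most $4\sqrt n$ in absolute value. The $\kappa_i$ are independent with mean $c_{j+1}$, and Cauchy-Schwarz gives $\E[\kappa_i^2]\le2$ and $|\kappa_i|\le\sqrt{b_{j+1}}$. Since $\tr\Pi_j\le k$,
\[ \E[(\bar\kappa-c_{j+1})^2]^{1/2}\le\sqrt{2/n}+k\sqrt{b_{j+1}}/n. \]
Next, $nr_j^2=\|u^j\|^2-\|\Pi_{j-1}u^j\|^2$. Conditioning on $\cF_{j-1}$ shows that $\E\|\Pi_{j-1}u^j\|^2\le kb_j$. By (\ref{eq:rule}), $\E[r_j^2]\le2$ and
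\[ \E|r_j-1|\le\E|r_j^2-1|\le1/n+\sqrt{b_j/n}+kb_j/n. \]
Write $r_j\bar\kappa-c_{j+1}=(r_j-1)c_{j+1}+r_j(\bar\kappa-c_{j+1})$, and use $2\sqrt{b_j/n}\le1/k+kb_j/n$. We conclude that the $j$'th term has expectation
\[ \frac{n^{3/2}}k\Big(c_{j+1}+O\Big(\frac1k+\frac{kb_{j+1}}n\Big)\Big). \]
Sum over $j$, noting that $\sum_jb_j=O(k(\beta^2+\log k))$ and that the missing term $c_1/k$ is $O(1/k)$. The lemma follows from (\ref{eq:HW}).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sign}]
Let $\delta=k^{-5/2}$. Call a run {\em regular} if, for all $j,l\le k$,
\begin{equation}\label{eq:regular}
\big|u^j\cdot u^l-n[j=l]\big|\le\delta n,\qquad\big|u^j\cdot g^l-nc_j[j=l]\big|\le\delta n,\qquad|(v^j)^TWv^j|\le\delta\sqrt n,
\end{equation}
where $[\cdot]$ denotes an indicator. We show that regular runs achieve the claimed energy, and then that irregular runs are rare.

If the first condition holds for $u^1,\dots,u^j$, their Gram matrix has smallest eigenvalue at least $n/2$. Then every vector $y$ satisfies
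\begin{equation}\label{eq:proj}
\|\Pi_jy\|^2\le\frac2n\sum_{l\le j}(y\cdot u^l)^2.
\end{equation}
In a regular run, $\|\Pi_{j-1}u^j\|$ and $\|\Pi_jg^{j+1}\|$ are therefore at most $\delta\sqrt{2kn}$. Since $y^j=k^{-1/2}\sum_{l>j}u^l$, we also have $\|\Pi_jy^j\|\le k\delta\sqrt{2n}$. The two factors in the $j$'th term of the first sum in (\ref{eq:energy}) are thus
\[ \sqrt{n/k}\,\big(1+O(1/k)\big)\qquad\text{and}\qquad\frac n{\sqrt k}\big(c_{j+1}+O(1/k)\big). \]
The second sum is $O(\delta n^{3/2})$. So $\frac12x^TWx=n^{3/2}(\cE+O(1/k))$ in every regular run.

If the couplings were Gaussian, $W$ would be a GOE matrix, and by Lemma~\ref{lem:gauss} the coordinates would be independent copies of the chain. For $j\ne l$ the chain has $\E[u_ju_l]=\E[u_jg_l]=0$, and $|u_j|\le2\sqrt k$ always. Hoeffding's inequality for subgaussian variables and a Gaussian tail bound then show that a run would be irregular with probability at most
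\begin{equation}\label{eq:irregular}
O(k^2)\,e^{-\Omega(n\delta^2/k^2)}=e^{-\Omega(k^9)}.
\end{equation}

To transfer this bound, we use the following inequality, valid for $b\in\R$ and $c\ge0$:
\begin{equation}\label{eq:swap}
\E_{a\in\{\pm1\}}\big[e^{ba-ca^2/2}\big]\le e^{3c^2/4}\,\E_{a\sim N(0,1)}\big[e^{ba-ca^2/2}\big].
\end{equation}
The two expectations are $e^{-c/2}\cosh b$ and $(1+c)^{-1/2}e^{b^2/(2+2c)}$. So (\ref{eq:swap}) follows from $1+c\le e^c$ and
\[ \ln\cosh b=\max_{|m|\le1}\big(bm+h(m)-\ln2\big)\le\frac{b^2}{2+2c}+\max_m\Big(\frac{cm^2}2-\frac{m^4}{12}\Big)=\frac{b^2}{2+2c}+\frac{3c^2}4, \]
where we used $\ln2-h(m)\ge m^2/2+m^4/12$.

Fix the internal randomness of Algorithm~\ref{alg:approx}, and consider the record of its first $j$ products $Wv^1,\dots,Wv^j$. This record determines the vectors $u^l$, $g^l$, $v^l$ up to index $j+1$. Given $W_0$, the conditioning argument of the previous proof applies to $W_1$. Writing $\rho=\sqrt{1-k^{-2}}$, it shows that the likelihood of the record is a constant times $e^{-F(W_0)}$, where
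\[ F(W_0)=\frac{k^2}2\sum_{l\le j}\Big(\big\|(I-\Pi_l)(Wv^l-\rho W_0v^l)\big\|^2+\tfrac12\big(v^l\cdot(Wv^l-\rho W_0v^l)\big)^2\Big). \]
For a fixed record, $F$ is a convex quadratic in the couplings. Its second derivative in $a_{ii'}$ is at most $k^2\big((\Pi_j)_{ii}+(\Pi_j)_{i'i'}\big)$.

In an irregular run, let $j\in\{0,\dots,k\}$ be the smallest number of products whose record determines a violation of (\ref{eq:regular}). The vectors $u^1,\dots,u^j$ were determined earlier, so (\ref{eq:proj}) holds for this $j$. Applied to coordinate vectors, it gives $(\Pi_j)_{ii}\le8k^2/n$. The second derivatives of $F$ are then at most $16k^4/n$. Applying (\ref{eq:swap}) to each coupling in turn, the likelihood of such a record under $\pm1$ couplings is at most $e^{96k^8}$ times its likelihood under Gaussian couplings. Integrating over these records, summing over $j$ and using (\ref{eq:irregular}), a run on $\pm1$ couplings is irregular with probability $e^{-\Omega(k^9)}$.

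Finally, $|H|\le n^{3/2}$ always, $\E\|W_1\|=O(\sqrt n)$, and $\E|\tr W_0|=O(\sqrt n)$. Together with (\ref{eq:HW}) and the energy of a regular run, these bounds prove the lemma.
\end{proof}

\section{Sampling at low temperature}
\label{app:sampling}

In this appendix we prove Theorem~\ref{thm:sampling} by rejection sampling, using a round of Algorithm~\ref{alg:main} as the proposal. The additional difficulty is to estimate the probability of proposing a given configuration. Implied constants may depend on $\beta$ and $\epsilon$, and we drop the subscript $\beta$ from $Z$, $G$ and $Q$.

\begin{proof}[Proof of Theorem \ref{thm:sampling}]
Take $k=\lceil\sqrt n\rceil$, and compute a rule with $V:=\beta\cE+\cS\ge\cP(\beta)-2/n$. For a run of Algorithm~\ref{alg:approx} on $W_0$, let $\bar m_i^j$ be the mean of $K_j(\cdot\mid m_i^{j-1},g_i^j)$, and define
\[ \ell=\sum_{i,j}\ln\frac{1+x_im_i^j}{1+x_i\bar m_i^j},\qquad\Lambda=\ell+\beta H(x). \]
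No factor vanishes, because the states $\pm1$ are absorbing. A sign $\sigma$ with mean $m$ satisfies $\E\ln(1+\sigma m)=\ln2-h(m)$. So Lemma~\ref{lem:gauss} gives $\E[\ell]=n\cS$ and $\E[\Lambda]=nV+O(\sqrt n\log n)$.

{\em Guided runs.} A run guided towards $z\in\{\pm1\}^n$ uses the kernel $K_j(m'\mid m,g)(1+z_im')/(1+z_i\bar m_i^j)$ at coordinate $i$, and is discarded if a denominator vanishes. If it is not discarded, it ends at $z$, and its likelihood is $e^\ell$ times that of the same ordinary run. Thus, for every instance and every nonnegative function $F$ of the run,
\begin{equation}\label{eq:guided}
\E\big[F\,[x=z]\,\big|\,a\big]=\E_z\big[Fe^{-\ell}\,\big|\,a\big],
\end{equation}
where $\E_z$ refers to guided runs and discarded runs contribute zero. Taking $F=e^\Lambda$ and summing over $z$ gives $\E[e^\Lambda\mid a]\le Z$. Hence $\E[(\Lambda-\ln Z)_+]\le1$, and
\[ \E[\Lambda]\le\E[\ln Z]\le n\cP(\beta)\le nV+2. \]
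The Gaussian Poincar\'e inequality gives $\mathrm{Var}(\ln Z)=O(n)$. Altogether, $\Sigma:=|\Lambda-nV|+|\ln Z-nV|$ has expectation $O(\sqrt n\log n)$.

{\em The proposal covers the Gibbs distribution.} By Markov's inequality, there is $R_0=O(\sqrt n\log n)$ such that, except with probability $\epsilon/2$, the magnitudes satisfy $\E[\Sigma\mid w]\le R_0/2$ and $\sum_ew_e^4=O(1)$. Condition on such magnitudes. They also satisfy $\max_ew_e=O(1)$ and $\sum_ew_e^2=O(n)$.

Let $Z_0=e^{nV-R_0}$, and let $\cA$ run Algorithm~\ref{alg:approx} and abort if $e^\Lambda<Z_0$. In the notation of Lemma~\ref{lem:hit}, $\alpha\ge1/2$. By (\ref{eq:guided}),
\begin{equation}\label{eq:Theta}
\Pr[Y=z\mid s]=\frac{e^{\beta H_s(z)}}{Z_0}\,\E[\Theta_{s,z}],
\end{equation}
where $\Theta_{s,z}\in[0,1]$ is the value of $Z_0e^{-\Lambda}[e^\Lambda\ge Z_0]$ on a run guided towards $z$, carried out in a random gauge. We can sample $\Theta_{s,z}$ in polynomial time. Equation (\ref{eq:Theta}) implies $\nu(s)/Q(s)\le Z(s)/(\alpha Z_0)$, so
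\[ D(\nu\|Q)\le\ln2+R_0+\E\big[|\ln Z-nV|\,\big|\,\text{no abort}\big]\le\ln2+2R_0. \]
Apply Lemmas~\ref{lem:triangle} and~\ref{lem:hit} with $X\sim G$ (so that $\mu=Q$), $\lambda=\beta$ and $\tau=n^{-1/4}$. Using (\ref{eq:max}), we get
\[ \E\ln\frac{G(X)}{\pi_s(X)}=O(\tau n+R_0/\tau)=O(n^{3/4}\log n). \]
The negative part of this logarithm has expectation at most 1, since $\E[\pi_s(X)/G(X)]\le1$. By Markov's inequality there is therefore $R=O(n^{3/4}\log n)$ such that, except with probability $\epsilon/2$ over $s$,
\begin{equation}\label{eq:good}
G\{z:\pi_s(z)<e^{-R}G(z)\}\le\epsilon/8,\qquad|\ln(Z/Z_0)|\le R,\qquad\max_z|H_s(z)|=O(n).
\end{equation}

{\em Rejection sampling.} Fix an instance satisfying (\ref{eq:good}), and let $s'$ be the noisy copy of $s$ formed in one round. By (\ref{eq:Theta}),
\[ \varrho(z):=Z_0e^{-\beta H_s(z)}\pi_s(z)=\E\big[e^{\beta(H_{s'}(z)-H_s(z))}\Theta_{s',z}\big]. \]
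With $\tau'=2\tau(1-\tau)$, the variable inside this expectation has second moment at most
\[ \prod_e\Big(1+\tau'\big(e^{-4\beta w_es_e\chi_e(z)}-1\big)\Big)\le\exp\Big(4\beta\tau'|H_s(z)|+O\Big(\tau'\sum_ew_e^2\Big)\Big)=e^{O(n^{3/4})}. \]
Averaging $2^{O(n^{3/4}\log n)}$ samples therefore gives $\hat\varrho\ge0$ with $\E|\hat\varrho-\varrho(z)|\le\epsilon e^{-5R}/8$.

A trial consists of running one round and, if it generates some $z$, accepting with probability $\min\{1,e^{-2R}/\hat\varrho\}$. If $\hat\varrho$ were exact, a trial would accept $z$ with probability $\min\{\pi_s(z),cG(z)\}$, where $c=e^{-2R}Z/Z_0\in[e^{-3R},e^{-R}]$. By (\ref{eq:good}), this vector of probabilities is within $c\epsilon/8$ of $cG$ in $\ell_1$. The acceptance rule is $e^{2R}$-Lipschitz in $\hat\varrho$, so the estimation error adds at most another $c\epsilon/8$.

It follows that an accepted configuration is distributed within $\epsilon/4$ of $G$ in total variation, and that a trial accepts with probability $c(1\pm\epsilon/4)$. After $O(e^{3R})$ trials, with probability at least $1-\epsilon/2$, some trial has accepted and the acceptance frequency is $c(1\pm\epsilon)$. We return the first accepted configuration, and estimate $Z=e^{2R}Z_0c$ from that frequency.
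\end{proof}

\end{document}
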